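\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\def\Cox{\hfill \Box}
\def\ee{\epsilon}
\def\E{{\bf E}}
\def\P{{\bf P}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\F{{\cal F}}
\def\G{{\cal G}}
\def\Var{\mbox{\rm Var}}

\begin{document}

\begin{center}
{\large \bf First-passage times are not tight on any graph of polynomial size}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

Give the edges of a graph of bounded degree IID passage times, and let $T$
be the time needed to travel between two vertices at distance $n$.  This
paper determines how large the graph must be if $T$ is to have small
fluctuations.

On $\Z^d$, Kesten (1993) placed the variance of $T$ between a constant and
a multiple of $n$.  In the plane, Pemantle and Peres (1994) and Newman and
Piza (1995) raised the lower bound to order $\log n$, and to a power of $n$
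in directions where the limit shape is curved.  Pemantle and Peres also
proved, for exponential times, that $T$ is not tight about its median.
This was extended to other distributions by Chatterjee (2019), by Damron,
Hanson, Houdr\'e and Xu (2020) and by Bates and Chatterjee (2020).  Spece
(2026a,b) reports on unrefereed drafts that propose variance of order
$n^{2/3}$ for isotropic planar metrics and curvature of the shape for
$\Z^2$.  All of these improvements are two-dimensional.  Divergence of the
variance on $\Z^d$, $d \geq 3$, is left open in the survey of Auffinger,
Damron and Hanson (2017).  At the other extreme, passage times can be tight
when the volume is exponential in $n$; see Benjamini and Zeitouni (2012).

We show that the dividing line is at volume $n^{\log n}$, up to a constant
in the exponent.  The lower bound uses no planarity, symmetry, limit shape
or regularity of growth, and it gives a power of $n$ on every graph of
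polynomial size.

\begin{thm} \label{th1}
There is an absolute constant $c > 0$ with the following property.  Let $G$
be a connected graph with $V < \infty$ vertices and degrees at most
$\Delta$, whose edges have IID nonnegative passage times with a lower
semicontinuous density.  Let $T$ be the passage time between two vertices
at graph distance $n \geq 1$, and put
$$ s = \exp \left( c \, {(\log n)^2 \over \log V} \right) . $$
Then $\P (a \leq T \leq a + s) \leq C / s$ for all $a$, where $C$ depends
only on $\Delta$ and the density.  In particular $\Var (T) \geq s^2 / 8$ as
soon as $s \geq 2C$.
\end{thm}

The form of $s$ cannot be improved.

\begin{thm} \label{th2}
For all integers $j \geq 10$ and $k \geq 1$ there is a graph with degrees
at most $128$ and $V \leq e^{5jk}$ vertices, two of them at a distance
$n \in [2^k , (2j+1) 2^k]$, such that for mean one exponential times
$$ \Var (T) \; \leq \; 64 \, e^{20 k / j} \; \leq \;
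   64 \exp \left( 210 \, {(\log n)^2 \over \log V} \right) . $$
\end{thm}

Thus $T$ cannot be tight about its median along a sequence of graphs with
$V = n^{o(\log n)}$, while the choice $j = k$ gives bounded variance with
$V \leq n^{11 \log n}$.  Among graphs with $V \leq n^D$, the smallest
possible fluctuation exponent is of order $1/D$ for large $D$.

\noindent{Remark:}  Every piecewise continuous density has a lower
semicontinuous version.  Theorem~\ref{th1} applies to infinite graphs of
polynomial growth, such as $\Z^d$, as explained at the end.  The constant
$c$ we obtain is very small, so on $\Z^2$ the theorem falls well short of
the conjectured exponent $1/3$.

\medskip
\noindent{\sc Proof of Theorem~\ref{th1}:}  Given the geodesic and the
passage times off it, the times along it are uniform on a polytope.  We
show that the size of the graph restricts the shape of this polytope, and
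that the restriction forces the sum of the coordinates to be spread out.

The polytopes in question are the following.  An {\em interval} is a set of
consecutive indices in $\{ 1 , \ldots , L \}$, and $u(I) = \sum_{i \in I} u_i$.
Given a number $d_I$ for each interval, let
$$ P = P(d) = \{ u \in [0,\infty)^L : u(I) \leq d_I
   \mbox{ for every interval } I \} . $$
Assume the volume $|P|$ is positive and let $\mu$ be the uniform law on
$P$.  The function $\log |P(d)|$ is concave by the Brunn--Minkowski
inequality.  It is differentiable because the bounding half-spaces have
distinct normals (see Schneider 2014, Chapter 7).  With
$\pi_I = \partial \log |P(d)| / \partial d_I \geq 0$ we therefore have
\begin{equation} \label{eq1}
|P(d + r)| \leq |P| \exp \Big( \sum_I \pi_I r_I \Big)
\end{equation}
for all real $r_I$ of either sign.  The {\em pressure} of a family of
intervals is the sum of $\pi_I$ over the family.  The {\em load} on an
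interval $A$ is
$$ \lambda (A) = \sum_{I \supseteq A} \pi_I , $$
and we write $\lambda(i)$ for $\lambda (\{ i \})$.  Translating the $i$th
coordinate gives, for $x \geq 0$,
\begin{equation} \label{eq2}
\mu (u_i > x) = |P(d - x {\bf 1}_{\{ I \ni i \}})| \, / \, |P|
   \leq e^{- \lambda (i) x} .
\end{equation}
For $1 \leq t < L$ let $P_t^-$ and $P_t^+$ be the projections of $P$ onto
the first $t$ and the last $L-t$ coordinates.  The theorem rests on a
deterministic statement.

\begin{lem} \label{main}
There are absolute constants $K, c, C$ for which the following holds.  Let
$m \geq 1$ be an integer.  Suppose that at least $K^{2m}$ indices $i$ have
$\lambda (i) \leq \kappa$, and that
\begin{equation} \label{eq3}
|P_t^- \times P_t^+| \leq e^{\Lambda} |P| ~\mbox{ for all } t .
\end{equation}
Then for all $a$ and all $h > 0$,
$$ \mu \Big( a \leq \sum_{i=1}^L u_i \leq a + h \Big) \leq
   C \sqrt{\kappa h} \, \exp \left( - {c \, m^2 \over m + \Lambda} \right) . $$
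\end{lem}

Let us first deduce the theorem.  Let $\varphi$ be the density.  For each
edge $e$ choose $(w_e , Y_e)$ uniformly from the region under the graph of
$\varphi$, and use $w_e$ as the passage time.  Let $(a_e , a_e + b_e)$ be
the component of the open set $\{ \varphi > Y_e \}$ that contains $w_e$.
Given all the $a_e$ and $b_e$, the variables $u_e = w_e - a_e$ are
independent and uniform on $(0 , b_e)$.

Geodesics are almost surely unique.  Call the two given vertices $o$ and
$z$.  Let $\F$ be generated by all the $a_e$ and $b_e$, the geodesic from
$o$ to $z$, and the passage times of the edges off that geodesic.  Consider
a self-avoiding path $\gamma = (\gamma_0 , \ldots , \gamma_L)$ from $o$ to
$z$ and number its edges $1 , \ldots , L$.  Put $S_j = w_1 + \cdots + w_j$,
and let $D_{ij} \leq \infty$ be the least time from $\gamma_i$ to
$\gamma_j$ using no edge of $\gamma$.  Any path between vertices of
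$\gamma$ is made up of edges of $\gamma$ and such detours.  So $\gamma$ is
a geodesic exactly when $S_j - S_i \leq D_{ij}$ for all $i < j$.  Together
with $0 \leq u_i \leq b_i$, this says that $u \in P(d)$, where
$$ d_I = \min \{ D_{ij} - a(I) , \; b(I) \} ~\mbox{ for }
   I = \{ i+1 , \ldots , j \} . $$
Hence the conditional law given $\F$ of the vector $u$ along the geodesic
is $\mu$, and $T - \sum u_i$ is $\F$-measurable.

The number of vertices enters only in checking (\ref{eq3}).  If $u \in P$,
the function $j \mapsto \min (S_j , S_t)$ changes by at most $D_{ij}$
between $i$ and $j$, and it is constant for $j \geq t$.  It follows that
$(\gamma_0 , \ldots , \gamma_t)$ remains a geodesic however the times of
the edges $t+1 , \ldots , L$ are altered.  The same is true with the two
halves of $\gamma$ exchanged.  So if $u \in P_t^- \times P_t^+$, then
$\gamma$ is the geodesic from $o$ to $\gamma_t$ followed by the geodesic
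from $\gamma_t$ to $z$.  Each vertex serves as $\gamma_t$ for at most one
pair $(\gamma , t)$ of this kind.  For the polytope of the actual geodesic
we obtain
$$ \E \sum_t {|P_t^- \times P_t^+| \over |P|} \; \leq \;
   \sum_\gamma \sum_t \E \, {|P_t^- (\gamma) \times P_t^+ (\gamma)|
   \over b_1 \cdots b_L} \; \leq \; V . $$
Thus (\ref{eq3}) holds with $\Lambda = 2 \log V$, except with probability
at most $1/V$.

Next choose $\eta > 0$ with $\P (u_e \leq \eta) \leq (4 \Delta)^{-2}$.
Count paths and subsets of their edges.  Except with probability at most
$2^{1-n}$, every self-avoiding path from $o$ of length at least $n$ has
$u_e > \eta$ on at least half of its edges.  So, except with probability at
most $2^{2-n}$, (\ref{eq2}) gives
$\sum_i e^{- \eta \lambda (i)} \geq \sum_i \mu (u_i > \eta) \geq L/4$.
Since $e^{-3} < 1/20$, at least $L/5 \geq n/5$ indices then have
$\lambda (i) \leq \kappa := 3 / \eta$.

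We may assume $n$ is large, since $s \leq n$ when $c \leq 1$.  Apply
Lemma~\ref{main} with the largest $m$ such that $K^{2m} \leq n/5$.  As
$V > n$, we find
$$ \P (a \leq T \leq a + s) \leq C \sqrt{\kappa s} \,
   \exp \left( - c' {(\log n)^2 \over \log V} \right) + {1 \over n} + 2^{2-n} $$
with $c'$ absolute.  Taking $c = \min (1 , 2c'/3)$ gives the theorem.

\medskip
The proof of Lemma~\ref{main} runs as follows.  Suppose the load changes
little from one length scale to the next.  Then a large amount of time can
be transferred between two blocks of that length without leaving $P$.  If
this happens at many scales, we make such transfers across one index $t$ at
all of these scales at once.  The left half of the combined move loses much
volume, by (\ref{eq1}).  The right half must gain as much, and this
contradicts (\ref{eq3}).  So the load decays with the length, and a long
block is free to fluctuate.  From here on $c$ and $C$ denote absolute
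constants that may change from line to line.

We need coordinates in which to make the transfers.  Fix a family of
disjoint intervals, called {\em blocks}.  An interval is {\em long} if it
meets at least two blocks, and {\em short} otherwise.  Let $y$ be the
vector of coordinates outside the blocks.  For fixed $y$, nonnegativity and
the constraints for short intervals confine the coordinates in each block
$A$ to a convex polytope $P_A$, separately for different blocks.  Let
$\nu_A$ be the density of the image of Lebesgue measure on $P_A$ under the
total $X_A = u(A)$.  We take it to vanish off the interior of its support.

\begin{lem} \label{coord}
Up to a null set, $P_A$ can be parametrized by $X_A$ and a point $\xi_A$ of
a unit cube so that Lebesgue measure becomes $\nu_A (X_A) \, dX_A \, d\xi_A$
and, for fixed $\xi_A$, the sum of $u$ over any initial or final segment of
$A$ is nondecreasing in $X_A$.
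\end{lem}

\noindent{\sc Proof:}  We use the triangular parametrization of Knothe
(1957).  Write the coordinates in $A$ as the increments of a sequence
$\sigma_0 , \ldots , \sigma_r$.  Every constraint bounds a difference
$\sigma_q - \sigma_p$.  So the indicator $f$ of the admissible sequences is
unchanged by adding a constant to all terms, and it satisfies
$f(\sigma \vee \sigma') f(\sigma \wedge \sigma') \geq f(\sigma) f(\sigma')$.
This inequality is preserved when variables are integrated out (Karlin and
Rinott 1980).  Hence the conditional law of $\sigma_q$ given
$\sigma_0 , \ldots , \sigma_{q-1}$ and $\sigma_r$ is stochastically
nondecreasing in these values, and it commutes with adding a constant.

Define $\sigma_1 , \ldots , \sigma_{r-1}$ in turn as the quantiles of these
laws given by the entries of $\xi_A$.  Then each $\sigma_q$ is a
nondecreasing function of $(\sigma_0 , \sigma_r)$ that commutes with adding
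a constant.  Compare the end values $(0 , X)$, $(0 , X + x)$ and
$(x , X + x)$.  This shows that raising the total by $x$ raises
$\sigma_q - \sigma_0$ by an amount in $[0,x]$.  $\Cox$

\medskip
A {\em move} adds constants to some of the totals $X_A$, keeping $y$ and
all the $\xi_A$ fixed.  Its {\em Jacobian} $J$ is the ratio of the new
value of $\prod \nu_A (X_A)$ to the old one.  Where $J > 0$ the move is
defined and preserves the short constraints.  If it carries
$E \cap \{ J > 0 \}$ into a set $\Omega \subseteq \R^L$, where
$E \subseteq P$, then
\begin{equation} \label{eq4}
\int_E J \, d\mu \leq |\Omega| \, / \, |P| .
\end{equation}
A long interval $I$ meets each block in an initial or final segment.  So
changing one total by $x$ changes $u(I)$ by an amount between $0$ and $x$.

A {\em pair} $(A,B)$ consists of an interval $A$ and either an interval $B$
to its right or $B = \emptyset$.  For a pair of blocks, the {\em transfer}
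of $x$ is the move that subtracts $x$ from $X_A$ and, if
$B \neq \emptyset$, adds $x$ to $X_B$.  A long interval is {\em sensitive}
to the pair if it meets $A \cup B$ and, in case $B \neq \emptyset$, does
not contain $A \cup B$.  The transfer changes $u(I)$ by at most $|x|$ for
sensitive $I$, and not at all for other long $I$.

For any pair let $\G$ be generated by the coordinates outside $A \cup B$
and, if $B \neq \emptyset$, by $u(A) + u(B)$.  Let $g$ be the conditional
density of $u(A)$ given $\G$ under $\mu$.  It is log-concave.  Define
$\rho (A,B)$ to be the least number such that
$$ \int \min (1 , x \| g \|_\infty) \, d\mu \leq \sqrt{x \, \rho (A,B)}
   ~\mbox{ for all } x > 0 . $$
This does not depend on a family of blocks.  Roughly, $1 / \rho$ is the
amount of time that can be transferred.  For single indices,
\begin{equation} \label{eq5}
\rho (\{ i \} , \emptyset) \leq \lambda (i) , \qquad
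\rho (\{ i \} , \{ j \}) \leq \lambda (i) + \lambda (j) .
\end{equation}
Indeed, here $g$ is uniform, so $\int \min (1 , x \| g \|_\infty) d\mu$ is
the probability that $u_i$ is within $x$ of the bottom of its conditional
range.  That requires $u_i < x$ or, in the second case, $u(I) > d_I - x$
for some $I \ni j$.  As in (\ref{eq2}), these events have probabilities
$x \lambda (i) + o(x)$ and $x \lambda (j) + o(x)$.  Letting $x \to 0$
bounds $\int \| g \|_\infty d\mu$, and (\ref{eq5}) follows from
$\min (1,r) \leq \sqrt r$.

\begin{lem} \label{jac}
Let $(A,B)$ be a pair of blocks, and let $p$ be the pressure of the
intervals sensitive to it.  For $x > 0$, the Jacobian of the transfer of
$x$ or of $-x$ satisfies
$\mu (J < 1/2) \leq 8 \sqrt{x (\rho (A,B) + p)}$.
\end{lem}

\noindent{\sc Proof:}  We may assume $xp \leq 1$.  Let $\alpha$ and
$\alpha'$ be the old and new values of $X_A$.  Given $\G$, the density $g$
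is proportional to $f h$.  Here $f = \nu_A \nu_B$, with $\nu_\emptyset = 1$,
and $h$ is the measure of the set of $(\xi_A , \xi_B)$ for which the long
constraints hold.  Define $h^+ \geq h$ in the same way with the sensitive
constraints relaxed by $x$.  By (\ref{eq1}),
$\int (h^+ / h) \, d\mu \leq e^{xp}$, so
$$ \mu \big( h^+ (\alpha) > {\textstyle{3 \over 2}} h(\alpha) \big)
   \leq 2 (e^{xp} - 1) \leq 4 x p . $$
Since $g$ is unimodal,
$\int (g(\alpha) - g(\alpha'))^+ d\alpha \leq \min (1 , x \| g \|_\infty)$.
Hence
$$ \mu \big( g(\alpha') < {\textstyle{3 \over 4}} g(\alpha) \big)
   \leq 4 \sqrt{x \rho (A,B)} . $$
Off these two events, $f(\alpha') > 0$ and
$h(\alpha') \leq h^+ (\alpha) \leq {3 \over 2} h(\alpha)$.  Therefore
$J = f(\alpha') / f(\alpha) \geq {3 \over 4} \cdot {2 \over 3}$.  $\Cox$

\medskip
The next lemma says that, in the absence of pressure, small transfers add
up to larger ones.

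\begin{lem} \label{series}
There is an absolute integer $M$ with the following property.  Let $(A,B)$
be a pair.  Take as blocks disjoint intervals
$A_1 , \ldots , A_M \subseteq A$ and $B_1 , \ldots , B_M \subseteq B$, the
latter empty just when $B$ is.  Let $p$ be the pressure of the long
intervals, omitting those that contain $A \cup B$ if $B \neq \emptyset$.
Then
$$ \rho (A,B) \leq {\textstyle{1 \over 4}} \max_i \rho (A_i , B_i) + C p . $$
\end{lem}

\noindent{\sc Proof:}  Until the last line the constants do not depend on
$M$.  Put $\bar\rho = \max_i \rho (A_i , B_i) + Mp$ and fix $x > 0$ with
$x \bar\rho \leq 1$.  Match a real number $X$ with $X + x$ or $X - x$
according as $\lfloor X/x \rfloor$ is even or odd.  The $i$th {\em flip} is
the transfer between $A_i$ and $B_i$ that takes $X_{A_i}$ to its match.
The flips divide the coordinate space into cubes of $2^M$ points, some of
which may have zero density.  The variables generating the $\sigma$-field
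$\G$ of $(A,B)$ are constant on each cube.

Let $\tilde\mu$ be Lebesgue measure divided by $|P|$, restricted to the
points that obey the short constraints and whose cube meets $P$.  Then
$\tilde\mu \geq \mu$.  Such points violate only constraints counted in $p$,
and by at most $Mx$.  By (\ref{eq1}) the mass of $\tilde\mu - \mu$ is at
most $e^{Mxp} - 1 \leq 2 x \bar\rho$.

Under $\tilde\mu$, given the cube, the $M$ binary coordinates are
independent.  Call $i$ {\em balanced} if the odds of the $i$th coordinate
lie in $[1/2 , 2]$.  If $i$ is not balanced, the $i$th flip has Jacobian
below $1/2$ with conditional probability at least $1/2$.
Lemma~\ref{jac} therefore gives
$\tilde\mu (i \mbox{ is not balanced}) \leq C \sqrt{x \bar\rho}$.  By
Markov's inequality the cubes with fewer than $M/2$ balanced indices have
mass at most $C \sqrt{x \bar\rho}$.  On any other cube, $u(A)$ takes values
in a translate of $x \Z$, each with conditional probability at most
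$C / \sqrt M$.  So for a small absolute $\delta$ and all large $M$, each
real interval of length $\delta \sqrt M x$ has conditional probability at
most $1/4$.

Let $E \in \G$ be the event $\| g \|_\infty > 4 / (\delta \sqrt M x)$.  A
log-concave density $g$ has standard deviation at most
$1 / \| g \|_\infty$.  So on $E$ there is a $\G$-measurable interval of
length $\delta \sqrt M x$ to which $g$ gives mass at least $3/4$.
Comparing the two estimates,
$$ {\textstyle{3 \over 4}} \mu (E) \leq {\textstyle{1 \over 4}} \tilde\mu (E)
   + C \sqrt{x \bar\rho} \leq {\textstyle{1 \over 4}} \mu (E)
   + C \sqrt{x \bar\rho} . $$
Thus $\mu (E) \leq C \sqrt{x \bar\rho}$, which is trivially true also when
$x \bar\rho > 1$.  In other words,
$\mu (\| g \|_\infty > r) \leq C (\bar\rho / (r \sqrt M))^{1/2}$ for all
$r > 0$.  Integration gives $\rho (A,B) \leq C \bar\rho / \sqrt M$.  Now
fix $M$ large.  $\Cox$

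\medskip
Put $R = 2M + 10$ and $K = 128 R$.  Call an index {\em light} if its load
is at most $\kappa$.  The main step is the decay of the load.

\begin{lem} \label{load}
Assume (\ref{eq3}), and let $H = C_* (1 + \Lambda / m)$ for a sufficiently
large absolute constant $C_*$.  Every interval containing $K^m$ light
indices has load at most $\kappa \, e^{1 - m/H}$.
\end{lem}

Lemma~\ref{main} follows quickly from this.  Divide the first $K^{2m}$
light indices into $K^m$ consecutive groups of $K^m$.  Pick one index from
each of the first $M^m$ even-numbered groups.  Make these, in order, the
leaves of an $M$-ary tree of depth $m$, and identify each node with the
smallest interval containing its leaves.

An interval meeting two children of a node contains one of $M - 1$
specified odd-numbered groups.  By Lemma~\ref{load}, Lemma~\ref{series}
therefore applies at every node with $B = \emptyset$ and
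$p \leq M \kappa e^{1 - m/H}$.  Starting from (\ref{eq5}), we find that the
root $A$ satisfies
$$ \rho (A , \emptyset) \leq 4^{-m} \kappa + C \kappa e^{-m/H}
   \leq C \kappa e^{-m/H} . $$
The probability in Lemma~\ref{main} is at most
$\sqrt{h \rho (A , \emptyset)}$, and $m/H = m^2 / (C_* (m + \Lambda))$.

\medskip
\noindent{\sc Proof of Lemma~\ref{load}:}  We may assume
$m \geq H \geq 25$.  Arrange the $K^m$ light indices, in order, as the
leaves of a $K$-ary tree, and identify nodes with intervals as above.
Loads are nondecreasing from the root to the leaves.  We suppose that the
root has load $\theta > \kappa e^{-m/H}$ and derive a contradiction.

{\em A subtree with regular loads.}  Label each node $v$ by
$\lfloor H \log (\lambda (v) / \theta) \rfloor \in \{ 0 , \ldots , m \}$.
There are at most $4^m$ possible sequences of labels from the root to a
leaf.  Keep only the leaves with the most common sequence.  Then go through
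the depths from the leaves upward.  At each depth keep either the nodes
with at least $R$ surviving children or those with fewer, whichever class
has more surviving leaves.  At least $(K/8)^m > (KR)^{m/2}$ leaves remain.
So the number $q$ of depths at which the first class was kept exceeds
$m/2$.

Retain $R$ children per node at these depths and one elsewhere, and
suppress the nodes with one child.  This leaves a complete $R$-ary tree of
nested intervals with levels $0 , \ldots , q$, where level $0$ consists of
single indices.  All nodes of level $k$ have the same label $\beta_k$, and
$2q \geq \beta_0 \geq \cdots \geq \beta_q \geq 0$.  Their loads lie between
$\theta_k := \theta e^{\beta_k / H}$ and $\theta_k e^{1/H}$.

Call a level $k > q/4$ {\em regular} if
$|\beta_j - \beta_k| \leq 16 |j - k|$ for all $j$.  The levels for which
this fails with some $j < k$ can be covered greedily by disjoint ranges
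$(j,k]$ over which $\beta$ falls by more than $16 (k-j)$.  There are thus
at most $q/8$ of them, and the same holds for $j > k$.  So at least
$q/2 \geq m/4$ levels are regular.

Let $v$ be a node of regular level $k$.  Since $e^{17/H} \leq 2$, any
descendant $v'$ of level $j$ has
\begin{equation} \label{eq6}
\lambda (v') \leq 2^{k-j} \theta_k , \qquad
\lambda (v') - \lambda (v) \leq 17 (k-j) \, 2^{k-j} \, \theta_k / H .
\end{equation}
For $j < k$ let $\rho_j$ be the maximum of $\rho (A,B)$ over pairs of
descendants of $v$ of level $j$.  By (\ref{eq5}),
$\rho_0 \leq 2^{k+1} \theta_k$.  For $j \geq 1$ apply Lemma~\ref{series}
with the first $M$ even-numbered children of $A$ and of $B$ as blocks.  An
interval counted in $p$ contains an odd-numbered child $v'$ of $A$ or $B$,
and does not contain $v$.  For given $v'$, the intervals with this property
have pressure $\lambda (v') - \lambda (v)$.  So by (\ref{eq6}),
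$$ \rho_j \leq {\textstyle{1 \over 4}} \rho_{j-1}
   + C (k-j) \, 2^{k-j} \, \theta_k / H . $$
Iterating, $\rho_{k-1} \leq C \theta_k (2^{-k} + 1/H)$.  Since
$k \geq m/8 \geq H/8$, we conclude that
\begin{equation} \label{eq7}
\rho (A,B) \leq C \theta_k / H ~\mbox{ for any two children $A , B$ of a
node of regular level $k$.}
\end{equation}

{\em Nested blocks around an index.}  Choose a random branch
$v_q \supset \cdots \supset v_0 = \{ t \}$, taking $v_{k-1}$ uniformly
among the children of $v_k$ numbered $3 , \ldots , R-2$.  Let $A_k$ and
$B_k$ be the first and last children of $v_k$.  From now on the blocks are
$A_q , \ldots , A_1$, to the left of $t$, and $B_1 , \ldots , B_q$, to its
right.

Call a long interval {\em $k$-sensitive} if it is sensitive to
$(A_k , B_k)$.  It then has an endpoint in $v_k$.  The {\em rank} of an
interval is the largest $k$, if any, for which it is $k$-sensitive.  An
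interval of rank $l$ does not contain $v_l$, and so it meets no block of
higher level.  Being long, it must contain child $2$ or child $R-1$ of
$v_l$.  If $k$ is regular and $l \geq k$, the loads of $v_l$ and of any of
its children differ by at most $C (l-k+1) \theta_k / H$.  So the intervals
of rank $l$ have pressure at most $C (l-k+1) \theta_k / H$.

For $j \leq l$ let $p_{jl}$ be the pressure of the intervals of rank $l$
with an endpoint in $v_j$, and put
$$ \hat p_k = \sum_{j \leq k} \sum_{l \geq k} 3^{k-j} p_{jl} . $$
The family of intervals containing child $2$ or $R-1$ of $v_l$, but not
$v_l$, is determined by $v_l$.  Given $v_l$, a fixed index lies in $v_j$
with probability at most $6^{-(l-j)}$.  Hence
$\E \hat p_k \leq C \theta_k / H$ for regular $k$.  By Markov's inequality
we can fix a branch, and a set ${\cal S}$ of at least $m/8$ regular levels,
such that
\begin{equation} \label{eq8}
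\hat p_k \leq C \theta_k / H ~\mbox{ for } k \in {\cal S} .
\end{equation}

{\em Many transfers at once.}  For $k \in {\cal S}$ let $\tau_k$ be the
transfer of $x_k = \ee H / \theta_k$ from $A_k$ to $B_k$, where $\ee$ is a
small absolute constant.  Write its Jacobian as $J_k = J_k^- J_k^+$, the
two factors coming from $A_k$ and $B_k$.  These transfers act on different
totals, so they commute and their Jacobians multiply.  Let $\tau_F$ be the
composition over $k \in F$.  By Lemma~\ref{jac}, (\ref{eq7}) and
(\ref{eq8}),
\begin{equation} \label{eq9}
\mu (J_k < 1/2) \leq C \sqrt \ee .
\end{equation}

Call $F \subseteq {\cal S}$ an {\em obstruction} at $u \in P$ if
$J_k \geq 1/2$ for all $k \in F$ and $\tau_F u \notin P$, while
$\tau_{F'} u \in P$ for every proper subset $F'$ of $F$.  Let $F$ be an
obstruction with least element $j$ and greatest element $k$.  A constraint
violated by $\tau_F u$ is long, and it is repaired by undoing any one of
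the transfers.  So it is violated by at most $x_k$, and it is both
$j$-sensitive and $k$-sensitive.  The intervals with the last property have
pressure at most $p = \sum_{l \geq k} p_{jl}$, and
$x_k p \leq C \ee \leq 1$.  Apply (\ref{eq4}), taking for $\Omega$ the set
gained by relaxing these constraints by $x_k$.  With (\ref{eq1}) this gives
$$ \mu (F \mbox{ is an obstruction}) \leq 2^{|F|} (e^{x_k p} - 1)
   \leq 2^{|F|+1} x_k \sum_{l \geq k} p_{jl} . $$
The sum of $2^{|F|}$ over all $F$ with extremes $j$ and $k$ is at most
$2 \cdot 3^{k-j}$.  Therefore
\begin{equation} \label{eq10}
\mu (k \mbox{ is the greatest element of some obstruction})
   \leq 4 x_k \hat p_k \leq C \ee .
\end{equation}

Given $u$, delete from ${\cal S}$ every $k$ for which the event in
(\ref{eq9}) or (\ref{eq10}) occurs.  The remaining set $F(u)$ contains no
obstruction, so $\tau_{F(u)} u \in P$.  Fix $\ee$ so small that each level
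is deleted with probability at most $1/4$.  Then
$|F(u)| \geq |{\cal S}| / 2$ with probability at least $1/2$.  There are at
most $2^m$ possible values of $F(u)$.  So there are a fixed $F$ with
$|F| \geq m/16$ and a set $E \subseteq P$ with $\mu (E) \geq 2^{-m-1}$ such
that
$$ \tau_F u \in P ~\mbox{ and }~ \prod_{k \in F} J_k^- J_k^+ \geq 2^{-m}
   ~\mbox{ for } u \in E . $$

{\em The two halves of the move.}  First make only the subtractions from
the blocks $A_k$, $k \in F$.  No long sum $u(I)$ increases.  More
precisely, $u(I)$ drops by at least the sum of $x_k$ over those $k \in F$
with $v_k \subseteq I$.  By (\ref{eq4}) and (\ref{eq1}),
$$ \int_E \prod_{k \in F} J_k^- \, d\mu \leq
   \exp \Big( - \sum_{k \in F} x_k \lambda (v_k) \Big) \leq e^{- \ee H m / 16} . $$
Next make only the additions to the blocks $B_k$.  The result agrees with
$u$ up to index $t$ and with $\tau_F u$ after it, so it lies in
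$P_t^- \times P_t^+$.  By (\ref{eq4}) and (\ref{eq3}),
$$ \int_E \prod_{k \in F} J_k^+ \, d\mu \leq e^\Lambda . $$
The Cauchy--Schwarz inequality now yields
$$ 2^{-3m-2} \leq 2^{-m} \mu (E)^2 \leq e^{\Lambda - \ee H m / 16} . $$
This is false when $C_* \geq 80 / \ee$.  The contradiction proves
Lemma~\ref{load}, and with it Lemma~\ref{main} and Theorem~\ref{th1}.
$\Cox$

\medskip
\noindent{\sc Proof of Theorem~\ref{th2}:}  The graphs are bounded-degree
versions of the hierarchical lattices studied by Derrida and Griffiths
(1989).  Consider graphs with two terminals.  To {\em double} such a graph,
place two copies in series.  To {\em fan} it, take $64$ disjoint copies and
two new terminals, and join each new terminal by an edge to the
corresponding terminal of every copy.  A {\em stage} is one doubling
followed by $j$ fannings.  Start from a single edge and perform $k$ stages.
The degrees are at most $128$, and $V \leq 2 (2 \cdot 65^j)^k \leq e^{5jk}$.
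Each stage changes the distance between the terminals from $n$ to
$2n + 2j$.

Sums and minima of IID copies, and sums of independent variables in
general, preserve log-concavity of densities.  So every passage time $X$
that arises has a log-concave density and distribution function $F$.  Let
$r_X (p)$ be the value of $\min (1 , F'/F)$ at the point where $F = p$.  It
is nonincreasing in $p$.  For $0 < \lambda \leq 1$, say $X$ is
{\em $\lambda$-steep} if $r_X (p) \geq \lambda (1 - 2p)$ for $p \leq 1/2$.
A single edge is $1$-steep.  We claim that a stage turns $\lambda$-steep
into $\lambda e^{-10/j}$-steep.

First consider doubling.  If $X$ is $\lambda$-steep, then
$e^{-\lambda x} F / (1 - 2F)$ is nondecreasing while $F < 1/2$.  Hence
$F(y + h) \geq {1 \over 2} e^{\lambda h} F(y)$ whenever $h \geq 0$ and
$e^{\lambda h} F(y) \leq 1/2$.  Let $X'$ be an independent copy of $X$, let
$F_2$ be the distribution function of $X + X'$, and choose $x$ with
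$F_2 (x) = 2^{-j}$.  With $Y = \min (x/2 , x - X')$ we have
$F(Y) \leq 2^{-j/2}$ and $F_2 (x) \leq 2 \E F(Y)$.  Taking
$e^{\lambda h} = 2^{j/2 - 1}$,
$$ F_2 (x + h) \geq \E F(Y + h) \geq {\textstyle{1 \over 4}}
   e^{\lambda h} F_2 (x) . $$
Concavity of $\log F_2$ gives
$r_{X + X'} (2^{-j}) \geq \lambda (1 - 4/(j-2)) \geq \lambda e^{-10/j}$.

Now consider fanning a graph with passage time $X$.  Let $W$ be an
independent sum of two exponentials.  We show that
$r_{X+W} (p) \geq r_X (11 p)$ for $p < 1/11$.  Choose $x$ with
$F_{X+W} (x) = p$.  If $F_X (x) \leq 11 p$, the inequality holds because
$(\log F_{X+W})' (x)$ is an average of values of $(\log F_X)'$ to the left
of $x$.  Otherwise $F_{X+W} (x+1) \geq 11 p \, \P (W \leq 1) > e p$, and
then $r_{X+W} (p) = 1$ by concavity.

The fanned time $X^*$ is the minimum of $64$ copies of $X + W$.  If
$p = 1 - (1 - p')^{64} \leq 1/2$, then $32 p' \leq p \leq 64 p'$, and
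differentiation gives
$$ r_{X^*} (p) \geq (1 - p) \, r_{X+W} (p') \geq (1 - p) \, r_X (p/2) . $$
After $j$ fannings the left side is therefore at least
$(1 - 2p) \, r_X (2^{-j})$.  Together with the estimate for doubling, this
proves the claim.

So $T$ is $e^{-10 k/j}$-steep, and its density at the lower quartile is at
least $e^{-10 k/j} / 8$.  By log-concavity its standard deviation is at
most $8 e^{10 k/j}$.  The second inequality of the theorem follows from
$\log n \geq k \log 2$ and $\log V \leq 5jk$.  $\Cox$

\medskip
Finally, let $G$ be an infinite connected graph of bounded degree in which
the ball of radius $r$ about $o$ has at most $r^D$ vertices for large $r$.
Suppose the passage times are as in Theorem~\ref{th1} and have finite mean,
and let $z$ be at distance $n$ from $o$.  Then $\E T = O(n)$.  By the path
count used above, every path from $o$ that leaves the ball of radius $n^2$
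takes time at least $\eta n^2 / 2$, except with exponentially small
probability.  So $T$ equals the passage time within that ball with
probability $1 - O(1/n)$, and Theorem~\ref{th1} gives
$$ \sup_a \P \big( a \leq T \leq a + n^{c / (2D)} \big)
   = O \big( n^{- c / (2D)} \big) , $$
uniformly in $z$.  This covers every direction in $\Z^d$, every infinite
connected subgraph of $\Z^d$ (percolation clusters, slabs and cones among
them), and Cayley graphs of infinite nilpotent groups.  Nor need the
passage times be identically distributed.  Independence, bounded means and
a common value of $\eta$ suffice, as is the case for exponentials whose
rates vary between two positive constants.

\end{document}
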